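\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Equidistribution of hypersingular Riesz minimizers]{Equidistribution at the Optimal Rate for Hypersingular Riesz Energy on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$-point minimizers of the Riesz $s$-energy, $s\ge3$, on a closed surface with a smooth external field and a positive limit density. We prove that they approach their limit distribution at the rate $N^{-1/2}$, up to a power of $\log N$. This holds in the Wasserstein distance, where no point set can do better, and in a scale-invariant form for the number of points in regions of every size. We also prove that the minimizers crystallize locally: in a ball containing $n$ points, all but about $\sqrt n$ of them have a nearly regular hexagon of neighbors. The proof combines the recent universal optimality theorem for the triangular lattice with a variation that inserts or removes a whole row of points.
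\end{abstract}

\maketitle

\section{Introduction}

Let $A\subset\R^p$ be a compact surface and let $q$ be a real function on $A$. For $s>2$ we study the $N$-point sets $\omega_N\subset A$ that minimize
\begin{equation}\label{energy}
E^q_{s,2}(\omega_N):=\sum_{\substack{x,y\in\omega_N\\x\ne y}}|x-y|^{-s}+N^{s/2}\sum_{x\in\omega_N}q(x).
\end{equation}
Hardin, Saff and Vlasiuk \cite{HSV} introduced this energy, in every dimension $d$, as a way to generate nodes with a prescribed density. They found the limit distribution of the minimizers and bounded their separation and covering radius. To use such nodes one also wants to know how accurately they sample the limit measure, especially in small regions, and how they are arranged. We answer both questions on closed surfaces for $s\ge3$, up to logarithmic factors.

For long-range kernels the first question has a large literature. Korevaar \cite{Kor} conjectured the rate $N^{-1/d}$ for Newtonian Fekete points on the sphere, and Marzo and Mas \cite{MM} obtained power rates for $0\le s<d$. For Coulomb gases, the error in the number of points in a box is at most of the order of its boundary \cite{RNS,PRN,AS}. These results rest on the high cost of an excess of charge. That mechanism disappears at $s=d$, where Damelin and Grabner \cite{DG} found a logarithmic rate. For $s>d$, Hardin, Lebl\'e, Saff and Serfaty \cite{HLSS} characterized the averaged microscopic behavior by a variational principle, without a rate. We know of no published rate of equidistribution for $s>d\ge2$.

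\subsection{Hypersingular Riesz kernels on surfaces}
Let $C_{s,2}$ be the constant of the Poppy-seed bagel theorem \cite{HS,BHS}. We use the following case of \cite[Theorems 2.1, 2.7 and 2.10]{HSV}.

\begin{thm}[\cite{HSV}]\label{thmA}
Let $A$ be a compact smooth surface, $s>2$, and $q$ continuous. Let $L_1$ be the number for which
\[
\rho_A:=\left(\frac{L_1-q}{(1+s/2)C_{s,2}}\right)_+^{2/s}
\]
is a probability density on $A$. Then the normalized counting measures of minimizers of \eqref{energy} converge weak$^*$ to $\mu_A^q:=\rho_A\mathcal H_2$. If $q<L_1$ on $A$, the minimizers have separation at least $cN^{-1/2}$ and covering radius at most $CN^{-1/2}$.
\end{thm}

The second result we use is the recent proof of the Cohn--Kumar conjecture \cite{CK} in the plane. Let $\Lambda$ be the triangular lattice of covolume one. The following form is \cite[Lemma 6.2]{OAI}; it is restated in \cite{FP}.

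\begin{thm}[\cite{OAI}]\label{thmB}
For every Gaussian $G(z)=e^{-t|z|^2}$ on $\R^2$, $t>0$, there is a real radial Schwartz function $f$ such that
\[
f\le G,\qquad \hat f\ge0,\qquad \hat f(0)-f(0)=\sum_{v\in\Lambda\setminus\{0\}}G(v).
\]
\end{thm}

A standard consequence is that $C_{s,2}=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}$.

Knowing the energy precisely does not give the optimal rate. Consider a region $R$ spacings wide whose density is too low by a fraction $\epsilon$. The excess energy is of order $\epsilon^2R^2$, while replacing the contents of the region costs order $R$ along its boundary. This comparison gives only $\epsilon\lesssim R^{-1/2}$, which corresponds to the rate $N^{-1/4}$.

We use instead that in a crystal one can open a cut by exactly one lattice vector and fill it with a new row of points. This gains order $\epsilon R$ and costs only a power of $\log R$. The difficulty is that a minimizer has defects and changes orientation, so there is no fixed lattice vector. We replace it by a random field of bonds whose mean is smooth and whose discontinuities are controlled by the energy.

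Several ingredients have precedents. Inserting a row is Volterra's construction of a dislocation, and the tensor it measures is Eshelby's \cite{Esh}. The lower bound for the energy localizes the linear programming method of \cite{CK}, and treats steep potentials in the manner of Theil \cite{Th}. The control of the orientation is a discrete relative of the rigidity estimates in \cite{MSZ,LL}. For crystallization of the planar Coulomb system see \cite{MS}, and for low-energy configurations on the sphere made of lattice patches see \cite{St}.

Section \ref{s_main} states the results, Section \ref{s_ex} gives two examples, and Section \ref{s_proofs} contains the proofs.

\subsection{Notation}
From now on we assume:
\begin{itemize}
\item[(H)] $A\subset\R^p$ is a compact connected $C^\infty$ surface without boundary, $s\ge3$, $q\in C^\infty(A)$, and $q<L_1$ on $A$.
\end{itemize}
We write $\hat\omega_N$ for any $N$-point minimizer of \eqref{energy}, $N\ge2$, and $C_s:=C_{s,2}$. The letters $c,C$ denote positive constants that may change from line to line and depend only on $A,s,q$. We identify $\R^2$ with $\C$ and write $D_R$ for the disc of radius $R$ about the origin. A set is \emph{Delone} if its separation is at least a fixed $\sigma>0$ and its covering radius is at most $C$. Its points are called \emph{sites}.

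\section{Main results}\label{s_main}

\subsection{The rate of equidistribution}

\begin{theorem}\label{main}
Assume {\rm(H)}.
\begin{enumerate}
\item For every Lipschitz function $f$ on $A$,
\[
\Big|\frac1N\sum_{x\in\hat\omega_N}f(x)-\int f\,d\mu_A^q\Big|\le C\operatorname{Lip}(f)\,\frac{\log^{16}N}{\sqrt N}.
\]
\item For every Borel set $B\subset A$ whose boundary is contained in a curve of length $\ell$,
\[
\big|\#(\hat\omega_N\cap B)-N\mu_A^q(B)\big|\le C\big(1+\ell\sqrt N\big)\log^{16}N.
\]
\end{enumerate}
\end{theorem}

Thus a geodesic disc that should contain $n\ge1$ points contains $n+O(\sqrt n\log^{16}N)$ points, wherever it lies and whatever its size.

\begin{remark}
Both bounds are optimal apart from the logarithm. For any $N$-point set, the distance to the set has integral at least $cN^{-1/2}$, so (1) cannot be improved. In (2), a boundary of length $\ell$ can be routed through order $\ell\sqrt N$ points of $\hat\omega_N$, and $B$ may include or omit them. We have not tried to lower the exponent $16$.
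\end{remark}

\subsection{Crystallization}
The triangular lattice of density $N\rho_A(x)$ has spacing $h_N(x):=(2/(\sqrt3N\rho_A(x)))^{1/2}$. Call $x\in\hat\omega_N$ \emph{$\epsilon$-hexagonal} if exactly six other points of $\hat\omega_N$ lie within $1.3h_N(x)$ of $x$, and they are within $\epsilon h_N(x)$ of the six vertices of a regular hexagon in the tangent plane with center $x$ and radius $h_N(x)$.

\begin{theorem}\label{crystal}
Assume {\rm(H)}. Let $0<\epsilon\le1/10$, $a\in A$ and $r>0$. The number of points of $\hat\omega_N$ within distance $r$ of $a$ that are not $\epsilon$-hexagonal is at most
\[
C\epsilon^{-2}\big(r\sqrt N\log^2N+\log^{15}N\big).
\]
\end{theorem}

\begin{remark}
For $2<s<3$ the tail of the kernel contributes a nonlocal term of relative size $N^{1-s/2}\gg N^{-1/2}$. We therefore expect Theorem \ref{main} to fail in that range on a general surface, but we do not prove this. We also do not treat higher dimensions, or fields for which $\rho_A$ vanishes somewhere.
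\end{remark}

\section{Examples}\label{s_ex}

\begin{example}
Let $A=\mathbb S^2$ and $q=0$. For every $s\ge3$, the minimal Riesz $s$-energy points have spherical cap discrepancy $O(N^{-1/2}\log^{16}N)$. This is the exponent in Korevaar's conjecture. For each fixed $\epsilon$, all but $O(\sqrt N\log^2N)$ of the points are $\epsilon$-hexagonal.
\end{example}

\begin{example}
Let $\rho$ be any smooth positive probability density on a closed surface, for instance a torus in $\R^3$. Take $s=4$ and $q=-3C_{4,2}\,\rho^2$, where $C_{4,2}\approx5.7834$. Then $L_1=0$ and (H) holds. The minimizers give equal-weight quadrature rules for $\rho\mathcal H_2$ whose error on Lipschitz functions is optimal up to a power of $\log N$.
\end{example}

\section{Proofs}\label{s_proofs}

\subsection{Estimates in the plane}
In this subsection $X\subset\C$ is any Delone set, $R\ge2$, and $\rho$ is a function on $\C$ with
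\[
c\le\rho\le C,\qquad|\nabla^j\rho|\le CR^{-j}\quad(j=1,2).
\]
The estimates are trivial for bounded $R$, so we take $R$ large. A \emph{weight} is a $C^2$ function $\phi$ supported in $D_R$ with $|\nabla^j\phi|\le CR^{-j}$ for $j=0,1,2$. Put $h=(2/(\sqrt3\rho))^{1/2}$ and
\[
U(x)=\sum_{y\ne x}|x-y|^{-s},\qquad m=\Big(1+\frac s2\Big)C_s\rho^{s/2},\qquad P=\frac s2C_s\rho^{1+s/2},
\]
\begin{equation}\label{F}
\F(\phi)=\sum_{x\in X}\phi(x)\big(U(x)-m(x)\big)+\int\phi P .
\end{equation}
Here $m$ and $P$ are the chemical potential and the pressure of the triangular lattice of density $\rho$.

The \emph{neighbors} of a site $x$ are the other sites within $1.3h(x)$ of it. If there are exactly six, let $\delta(x)$ be the least number, truncated at $1$, such that they lie within $\delta(x)$ of the six vertices of a regular hexagon with center $x$ and radius $h(x)$. Otherwise put $\delta(x)=1$.

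Fix a small constant $\epsilon_0$ and call $x$ \emph{good} if $\delta(x)\le\epsilon_0$. Let $\Lambda_x\ni x$ be the triangular lattice of spacing $h(x)$ determined by a best hexagon; if $x$ is not good, its orientation is arbitrary. For $r\ge1$ put
\[
\delta_r(x)=R^{-1}+\max_{|y-x|\le20rh(x)}\delta(y),\qquad \D=R+\sum_{x\in D_{5R}}\delta(x)^2 .
\]
Call $x$ \emph{$r$-regular} if $r^2\delta_r(x)\le\epsilon_0$.

\begin{lemma}\label{chart}
If $x$ is $r$-regular, each $z\in\Lambda_x$ with $|z-x|\le10rh(x)$ lies within $Cr^2\delta_r(x)$ of a unique site $\Phi_x(z)$. The map $\Phi_x$ preserves adjacency, and its image contains every site within $9rh(x)$ of $x$.
\end{lemma}

\begin{proof}
The lattices of two neighboring good sites share an equilateral triangle up to an error $O(\delta_r)$. Join $x$ to $z$ by $O(r)$ bonds of $\Lambda_x$ and follow this path from site to neighboring site. After $j$ steps the error is $O(j\delta_r)$ in direction and spacing, and $O(j^2\delta_r)$ in position. For small $\epsilon_0$ this is less than $\sigma/4$, which gives uniqueness. Every point of the smaller disc is within $0.6h$ of some $\Phi_x(z)$, and no other site is that close to a good site.
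\end{proof}

\begin{proposition}\label{stability}
If $\chi\ge0$ is a weight and $\phi=\chi^2$, then
\[
\F(\phi)\ge c\sum_x\phi(x)\delta(x)^2-CR\log R .
\]
\end{proposition}

\begin{proof}
For a radial kernel, let $Z(\rho)$ be its energy per point in the triangular lattice of density $\rho$. Define $\F$ for this kernel by \eqref{F} with $m=Z+\rho Z'$ and $P=\rho^2Z'$. The result is linear in the kernel. We write
\[
|z|^{-s}=\int_0^\infty e^{-t|z|^2}\,d\varpi(t),\qquad d\varpi=\frac{t^{s/2-1}\,dt}{\Gamma(s/2)},
\]
and split the integral at a large constant $t_0$, chosen in step (iii).

\smallskip
\textbf{(i) The Gaussians with $t\le t_0$.} Let $G=e^{-t|z|^2}$ and $\ell=t^{-1/2}$. Poisson summation gives $Z'\ge c\ell^2$ and $|Z^{(j)}|\le C\ell^2$ for $j\le3$. We claim that
\begin{equation}\label{gauss}
\F_G(\phi)\ge-C\ell^2R\min(\ell,R).
\end{equation}
Since $s\ge3$, the integral of this bound over $t\le t_0$ is $-O(R\log R)$. For $\ell\ge R$ the claim follows from $U_G\ge0$ and $P\ge0$.

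Let $\ell<R$ and $r=(\ell R)^{1/2}$. Write $\phi=\sum\chi_j^2$ with $O(R/\ell)$ functions $\chi_j\ge0$, each supported in a disc of radius $r$ and satisfying $|\nabla^i\chi_j|\le Cr^{-i}$ for $i\le2$. Fix $j$, and let $\rho_0$ be the value of $\rho$ at the center of the disc. Rescaling Theorem \ref{thmB} gives $f\le G$ with $\hat f\ge0$ and $\rho_0\alpha-f(0)=Z(\rho_0)$, where $\alpha=\hat f(0)$.

By Poisson summation, $Z(\rho)\ge\rho\alpha-f(0)$ for every $\rho$. Hence $\alpha=Z'(\rho_0)\asymp\ell^2$, and at the density $\rho_0$ we have $m=2\alpha\rho_0-f(0)$ and $P=\alpha\rho_0^2$. Moreover, $f\le G$ implies
\[
\alpha-\hat f(k)=\int f(z)(1-\cos2\pi k\cdot z)\,dz\le\int G(z)(1-\cos2\pi k\cdot z)\,dz\le C\alpha\ell^2|k|^2 .
\]
So $\hat f(k)\ge\alpha\hat\eta(\ell k)$ for a fixed radial Schwartz function $\eta$ with $0\le\hat\eta\le1$ and $\hat\eta(0)=1$. Put $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$ and $\psi=\chi_j(m+f(0))/(2\alpha)$. Since $\eta_\ell$ is positive definite,
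\begin{align*}
\sum_x\chi_j^2U_G&\ge\sum_{x\ne y}\chi_j(x)\chi_j(y)G(x-y)\\
&\ge\alpha\sum_{x,y}\chi_j(x)\chi_j(y)\eta_\ell(x-y)-f(0)\sum_x\chi_j^2\\
&\ge2\alpha\sum_x\chi_j\cdot(\eta_\ell*\psi)-\alpha\int\psi^2-f(0)\sum_x\chi_j^2 .
\end{align*}
As $\eta_\ell*\psi=\psi+O(\ell^2/r^2)$, we obtain
\[
\F_G(\chi_j^2)\ge\int\chi_j^2\Big(P-\frac{(m+f(0))^2}{4\alpha}\Big)-C\ell^4 .
\]
As a function of $\rho$, the bracket vanishes at $\rho_0$. So does its derivative, because $dP/d\rho=\rho\,dm/d\rho$. It is therefore $O(\ell^2r^2/R^2)$ on the disc, and $\F_G(\chi_j^2)\ge-C\ell^4$. Summing over $j$ proves \eqref{gauss}.

\smallskip
\textbf{(ii) The remaining kernel: nearest neighbors.} This kernel is $g(|z|^2)$, where $g(p)=\int_{t_0}^\infty e^{-tp}d\varpi(t)$. For large $t_0$,
\begin{equation}\label{steep}
t_0^j\,g\le(-1)^jg^{(j)}\le(2t_0)^jg\qquad(j=1,2,\ p\ge c).
\end{equation}
In steps (ii) and (iii) only the terms $O(R)$, and the size required of $R$, may depend on $t_0$.

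Put $g_1=g(h^2)$ and $J=\rho Z'=-\sum_v|v|^2g'(|v|^2)$, where the sum is over the lattice of spacing $h$. Then $Z\le Cg_1$ and $J\asymp t_0g_1$. The Voronoi cells $V_x$ are bounded, so
\[
\F_g(\phi)=\sum_x\phi(x)\big[U_g-Z+J(\rho|V_x|-1)\big]+O(R).
\]
Split each of $U_g,Z,J$ into the part due to the neighbors, marked n, and the rest, marked f. Put $e_{xy}=|x-y|^2/h(x)^2-1$. Let $e(x)$ be the mean of $e_{xy}$ over the neighbors if $x$ is good, and $0$ otherwise. The bracket equals $W^{\rm n}+W^{\rm f}$, where
\[
W^{\rm n}=U^{\rm n}-Z^{\rm n}+J(\rho|V_x|-1)-J^{\rm f}e,\qquad W^{\rm f}=U^{\rm f}-Z^{\rm f}+J^{\rm f}e .
\]

Suppose that $x$ is good. Then $V_x$ is the hexagon determined by its neighbors, and its area is a smooth function of their distances and of the angles $\alpha_j$ between them. When all distances are $h$, the area is $\frac14h^2\sum\tan(\alpha_j/2)$, which has a nondegenerate minimum at equal angles. Taylor's formula, and then \eqref{steep} with convexity, give
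\begin{align*}
\rho|V_x|-1&\ge e+c\,\delta^2-C\sum_ye_{xy}^2,\\
U^{\rm n}-Z^{\rm n}&\ge-J^{\rm n}e+cg_1\sum_y\min(t_0^2e_{xy}^2,\,t_0|e_{xy}|).
\end{align*}
If $\epsilon_0$ is small and $t_0$ is large, it follows that $W^{\rm n}\ge ct_0g_1\delta^2$.

Call $x$ \emph{crowded} if $|x-y|^2\le h(x)^2-3t_0^{-1}\log t_0$ for some other site $y$. At every site $W^{\rm n}\ge U^{\rm n}-Ct_0g_1$, and at a crowded site $U^{\rm n}\ge t_0^3g_1$.

Now suppose that $x$ is not good and that no crowded site lies within a suitable distance $C$ of $x$. In a packing of equal discs, the circumscribed regular hexagon is the unique Voronoi cell of least area \cite{FT}. By compactness, $\rho|V_x|\ge1+c$ once $t_0$ and $R$ are large, with $c$ depending on $\epsilon_0$. So again $W^{\rm n}\ge ct_0g_1$.

Each remaining site loses at most $Ct_0g_1$. This is paid for by a nearby crowded site, which is charged a bounded number of times. The values of $\phi g_1$ at the two sites differ by $O(1/R)$. Altogether,
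\begin{equation}\label{near}
\sum_x\phi W^{\rm n}\ge ct_0\sum_x\phi g_1\delta^2-O(R).
\end{equation}

\smallskip
\textbf{(iii) The remaining kernel: distant shells.} Let $S_r$ be the set of vectors of length $r\ge\sqrt3$ in the triangular lattice of unit spacing. Let $J_r$ be the share of $S_r$ in $J$. By \eqref{steep}, $J_r\le Ct_0r^4e^{-ct_0r^2}g_1$.

For an $r$-regular site $x$, let $e_r(x)$ be the mean of $|y-x|^2/(rh(x))^2-1$ over the sites $y$ that correspond to $S_r$ under $\Phi_x$. By convexity these sites contribute at least $\#S_r\,g(r^2h^2)-J_re_r(x)$ to $U^{\rm f}$. At the other sites we drop this shell, at a loss of at most $CJ_r$.

Call a quantity \emph{small} if it is at most $Cr^C\sum\phi J_r\delta^2+e^{-r}O(R)$. The sum of $\phi J_r\delta_{Cr}^2$ over all sites is small. Hence so is the sum of $\phi J_r$ over the sites within distance $Cr$ of one that is not $r$-regular. We claim that
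\begin{equation}\label{shell}
\Big|\sum_{x\ r\text{-regular}}\phi J_re_r-\sum_x\phi J_re\Big|\quad\text{is small.}
\end{equation}

Let $u$ be a displacement of the lattice, extended affinely on each triangle. Then
\[
v\cdot(u(v)-u(0))=\int_0^1v\cdot\nabla u(\tau v)v\,d\tau .
\]
On each triangle, $v\cdot\nabla u\,v$ is a linear combination of the linearized strains of the three sides. Average over $v\in S_r$ and over the twelve symmetries of the lattice, and apply the result to the displacement in Lemma \ref{chart}. This gives
\[
e_r(x)=\sum_\beta c_r(\beta)\,e_{\Phi_x\beta}+O\big(r^C(\delta_r(x)^2+R^{-1})\big).
\]
Here $\beta$ runs over the lattice bonds within $r+2$ spacings of $x$, the coefficients are invariant under the twelve symmetries, and $\sum|c_r(\beta)|\le Cr^C$. Testing with a dilation gives $\sum c_r(\beta)=1$.

Fix a bond of $X$ such that all sites within distance $Cr$ of it are $r$-regular. As $x$ varies, the coefficients with which this bond occurs in $e_r(x)$ are the numbers $c_r(\beta)$, where $\beta$ runs over one of the three classes of parallel bonds. They add up to $1/3$. This is also the total coefficient of the bond in $\sum_xe(x)$. The other bonds, and the variation of $\phi J_r$ over distances $Cr$, contribute small quantities. This proves \eqref{shell}.

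Summing over the shells gives
\[
\sum\phi W^{\rm f}\ge-Ct_0e^{-ct_0}\sum\phi g_1\delta^2-O(R).
\]
We fix $t_0$ so large that this is absorbed by \eqref{near}. Together with (i), this proves the proposition.
\end{proof}

The next lemma supplies a competitor. It is a lattice that follows the varying density by means of sparse dislocations.

\begin{lemma}\label{competitor}
There is a Delone set $Y\subset\C$ whose functional \eqref{F} satisfies $|\F_Y(w1_D)|\le CR\log^2R$ for every disc $D\subset D_{2R}$ and every $w$ with $|w|+R|\nabla w|\le C$.
\end{lemma}

\begin{proof}
Take a square grid of side $\sqrt R$, and let $d(z)$ be the distance to the nearest center of a square. We construct a map $\theta:\{d>0\}\to\C/\Lambda$ with
\begin{equation}\label{phase}
\nabla\theta=\sqrt\rho\,I+O(d^{-1}),\qquad|\nabla^2\theta|\le Cd^{-2}.
\end{equation}
Near a vertex $a$ of the grid put $\theta=\theta_a:=\sqrt{\rho(a)}\,(z-a)$. For adjacent vertices, $\theta_a-\theta_{a'}$ has gradient $O(R^{-1/2})$, so near their edge it stays within $O(1)$ of a fixed vector of $\Lambda$. We interpolate smoothly between the two along the edge.

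Around a square with vertex $a$ and center $z_0$, the map $\theta-\theta_a$ then has a bounded period $v\in\Lambda$. The function $\theta-\theta_a-v\arg(z-z_0)/2\pi$ is single-valued and has bounded oscillation. We extend it smoothly so that it is constant in the middle of the square. This gives \eqref{phase}.

Let $Y=\theta^{-1}(0)\cap\{d\ge C\}$. Outside bounded neighborhoods of the centers, the preimages of a fundamental cell of $\Lambda$ tile the plane, and each contains one point of $Y$. Fix $x\in Y$, and put $d=d(x)$, $F=\nabla\theta(x)$ and $n=\det F=\rho(x)+O(d^{-1})$. The cell of $x$ has area $1/n+O(d^{-2})$.

The points of $Y$ within distance $cd$ of $x$ have the form $x+F^{-1}v+O(|v|^2d^{-2})$ with $v\in\Lambda$. For $r\ge cd$, both $Y-x$ and $F^{-1}\Lambda$ have
\[
\pi r^2\rho(x)+O(r+r^2/d+r^3/R)
\]
points in $D_r$; for $Y$ this follows from the tiling and \eqref{phase}. We compare the near points one by one and the far points by summation by parts. Since $s\ge3$ and $d\le\sqrt R$, we find
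\[
U_Y(x)=\sum_{v\ne0}|F^{-1}v|^{-s}+O(d^{-2}\log R)=C_sn^{s/2}+O(d^{-2}\log R).
\]
The last step uses that $\Lambda$ is, by symmetry, a critical point among lattices of covolume one.

The function $n\mapsto C_sn^{s/2}-m+P/n$ has a double zero at $n=\rho$. Hence the site $x$ and its cell together contribute $O(d^{-2}\log R)$ to $\F_Y(w1_D)$. The sum of $d^{-2}$ is $O(\log R)$ in each of the $O(R)$ squares. The centers and the boundary of $D$ contribute $O(R)$.
\end{proof}

Define the matrix
\[
\Sigma(x)=\big(U(x)-m(x)\big)I+s\sum_{y\ne x}\frac{(x-y)\otimes(x-y)}{|x-y|^{s+2}} .
\]
It vanishes if $X$ is a triangular lattice of density $\rho(x)$.

\begin{lemma}\label{stress}
$\displaystyle\sum_{x\in D_{2R}}\big(|U-C_s\rho^{s/2}|^2+|\Sigma|^2\big)\le C\D$.
\end{lemma}

\begin{proof}
Put $\delta^*(z)=R^{-1}+\sum_y(1+|z-y|)^{-3}\delta(y)$. Let $g$ be a Schwartz function and let $x$ be a site nearest to $z$. Split $g$ into smooth dyadic pieces. By Lemma \ref{chart}, the sums of the piece at scale $r$ over $z-X$ and over $z-\Lambda_x$ differ by at most $Cr^{-10}\min(1,r^2\delta_r(x))$. Therefore
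\begin{equation}\label{schwartz}
\Big|\sum_{y\in X}g(z-y)-\sum_{y\in\Lambda_x}g(z-y)\Big|\le C_g\,\delta^*(z).
\end{equation}

Choose a Schwartz function $\eta$ such that $\hat\eta=1$ near $0$ and $\hat\eta$ is supported in a small disc. By Poisson summation, the sum of $\eta(z-y)$ over $\Lambda_x$ is exactly $\rho(x)$. So $n(z):=\sum_{y\in X}\eta(z-y)$ satisfies $|n-\rho|\le C\delta^*$.

Let $k$ be $|z|^{-s}$ or $z_iz_j|z|^{-s-2}$, smoothly cut off near $0$. Then $k_0=k-k*\eta$ is a Schwartz function, and
\[
\sum_yk(x-y)=\sum_yk_0(x-y)+(k*n)(x).
\]
Since $|k(z)|\le C(1+|z|)^{-3}$, this differs from the same sum over $\Lambda_x$ by at most $C\delta^*(x)+CR^{-1}\log R$. The sites outside $D_{5R}$ contribute $O(1/R)$ to $\delta^*(x)$. Young's inequality finishes the proof.
\end{proof}

A \emph{slip field} is a function $b:X\to\C$ such that either $b(x)=0$, or $x$ is a good site in $D_R$ and $x+b(x)$ is one of its neighbors. Its cost is
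\[
\Q(b)=\sum_{x\ne y}\frac{|b(x)-b(y)|^2}{|x-y|^3}.
\]
We write $\mathbf e_1$ for the first coordinate vector.

\begin{lemma}\label{random}
Let $\phi:\C\to[0,1]$ be $(C/R)$-Lipschitz and supported in $D_R$. For either sign there is a random slip field $b$ such that
\[
\E\,\Q(b)\le C\D\log^2R,\qquad\sum_x\Big|\E\,b(x)\mp\frac3{2\pi}h(x)\phi(x)\mathbf e_1\Big|^2\le C\D .
\]
\end{lemma}

\begin{proof}
\textbf{(i) The orientation.} Let $a_x$ be a shortest nonzero vector of $\Lambda_x-x$. The complex number $a_x^6$ does not depend on the choice. We first find a function $v$ such that
\begin{equation}\label{orient}
\sum_{x\in D_{2R}}|v(x)-a_x^6|^2\le C\D,\qquad\sum_{\substack{x,y\in D_{2R}\\x\ne y}}\frac{|v(x)-v(y)|}{|x-y|^3}\le C\D\log^2R .
\end{equation}

Consider the triangles $\Delta\subset D_{4R}$ whose vertices are mutually neighboring good sites. Let $a_1,a_2,a_3\in\C$ be the sides of $\Delta$, oriented counterclockwise, and let $\delta_\Delta$ be the largest value of $\delta$ at its vertices. Then $a_j^6-a_1^6=O(\delta_\Delta)$. Since $a_1+a_2+a_3=0$,
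\begin{equation}\label{seven}
a_1^7+a_2^7+a_3^7=7a_1a_2a_3(a_1a_2+a_2a_3+a_3a_1)^2=O(\delta_\Delta^2).
\end{equation}

Put $F=\sum_\Delta a_1^61_\Delta$. For a test function $\varphi$, let $\varphi_j$ and $\varphi_\Delta$ be its means over the $j$th side and over $\Delta$. Green's formula gives
\[
2i\int F\,\bar\partial\varphi=\sum_\Delta a_1^6\sum_ja_j\varphi_j
=\sum_\Delta\sum_j\Big[a_j^7\varphi_j-a_j^7\varphi_\Delta+(a_1^6-a_j^6)a_j(\varphi_j-\varphi_\Delta)\Big].
\]
The first terms cancel on each side shared by two triangles. The other sides lie near $\partial D_{4R}$ or near a site with $\delta\ge c$, so there are $O(\D)$ of them. The second terms are controlled by \eqref{seven}. In the third terms, $\varphi_j-\varphi_\Delta$ is the integral of $\nabla\varphi$ against a bounded vector field on $\Delta$. Consequently
\[
\bar\partial F=\pi_0+\operatorname{div}g,\qquad\|\pi_0\|+\|g\|_2^2\le C\D,
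\]
where $\pi_0$ is a measure supported in $\overline{D_{4R}}$ and $\|\pi_0\|$ is its total variation.

Let $\eta$ be a mollifier supported in a small fixed disc. Put $k=\eta*(\pi z)^{-1}$ and $v=k*\pi_0$. Then $\eta*F-v=\eta*F_2$, where $F_2=(\pi z)^{-1}*\operatorname{div}g$ satisfies $\|F_2\|_2\le C\|g\|_2$ by Plancherel's theorem. Lemma \ref{chart} shows that $(\eta*F)(x)=a_x^6+O(\delta_1(x))$. This gives the first bound in \eqref{orient}.

Since $|\nabla k|\le C(1+|z|)^{-2}$, we have $\int_{D_{10R}}|k(z+\zeta)-k(z)|\,dz\le C|\zeta|\log R$ for $|\zeta|\le4R$, and likewise for sums over sites. Summing against $|\zeta|^{-3}$ and integrating against $|\pi_0|$ gives the second bound.

\smallskip
\textbf{(ii) Random rounding.} Choose an angle $\omega$ with density $(1\pm\cos\omega)/2\pi$, and independently a number $\xi$ uniform in $[0,1]$. For $\zeta\ne0$ let $a_\omega(\zeta)$ be the sixth root of $\zeta/|\zeta|$ closest to $e^{i\omega}$. Each root $a$ is chosen with probability $\frac16\pm\frac1{2\pi}\operatorname{Re}a$. Hence $\E\,a_\omega(\zeta)=\pm\frac3{2\pi}\mathbf e_1$ for every $\zeta$. Define
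\[
\tilde b(x)=h(x)\,a_\omega(v(x))\quad\text{if }\ \xi<\phi(x)\min\big(1,|v(x)|h(x)^{-6}\big),
\]
and $\tilde b(x)=0$ otherwise. This field is bounded, and
\[
\E|\tilde b(x)-\tilde b(y)|\le C\big(|v(x)-v(y)|+|x-y|/R\big).
\]

If $x$ is good and $\tilde b(x)\ne0$, let $b(x)$ be the vector from $x$ to a neighbor that is closest to $\tilde b(x)$. Otherwise put $b(x)=0$. With $\kappa(x)=\delta(x)+|v(x)-a_x^6|$ we have
\[
|b-\tilde b|\le C\kappa,\qquad\E\,\tilde b=\pm\frac3{2\pi}h\phi\,\mathbf e_1+O(\kappa),\qquad\sum_{x\in D_{2R}}\kappa^2\le C\D .
\]
Both assertions now follow from \eqref{orient}. The pairs with a point outside $D_{2R}$ contribute $O(R)$ to $\Q(b)$.
\end{proof}

\subsection{Almost minimal configurations on the surface}
Put $L=\sqrt N$ and $M=LA$, and assume that $N$ is large. On $M$ let $\rho_M(z)=\rho_A(z/L)$, so that $\int_M\rho_M=N$. Define $m_M$ and $P_M$ from $\rho_M$ as before; then $m_M(z)=L_1-q(z/L)$. For a finite set $X\subset M$ of any cardinality put
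\[
U_M(x)=\sum_{y\ne x}|x-y|^{-s},\qquad\Omega(X)=\sum_{x\in X}\big(U_M(x)-m_M(x)\big).
\]
Define $\F_M$ as in \eqref{F}. The set $L\hat\omega_N$ minimizes $\Omega$ among $N$-point sets.

We call $X$ \emph{$\Theta$-minimal} if it is Delone in $M$, is a critical point of $\Omega$, and satisfies $\Omega(X)\le\Omega(Y)+\Theta$ for every finite $Y\subset M$.

Every point of $M$ is the center of a conformal chart $\Psi:D_{c_0L}\to M$. We may assume that $\Psi$ is uniformly bi-Lipschitz, covers a ball of radius $cL$ in $M$, and satisfies $|\nabla^j\Psi|\le C_jL^{1-j}$. Let $\lambda$ be its conformal factor and let $K(x,y)=|\Psi(x)-\Psi(y)|^{-s}$. Then
\begin{equation}\label{kernel}
\begin{aligned}
K&=\lambda(x)^{-s}|x-y|^{-s}+O(L^{-1}|x-y|^{1-s}),\\
\nabla_xK&=\lambda(x)^{-s}\nabla_x|x-y|^{-s}+O(L^{-1}|x-y|^{-s}).
\end{aligned}
\end{equation}
We pull back the sites of $X$ and the density $\rho=\lambda^2\rho_M\circ\Psi$ to $D_{c_0L/2}$, and extend them to a Delone set and a density on $\C$. The previous subsection then applies for $2\le R\le c_1L$, where $c_1=c_0/100$. We call $D_R$ a \emph{window}. Since $s\ge3$, on $D_{10R}$ we have
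\begin{equation}\label{transfer}
U_M=\lambda^{-s}U+O(L^{-1}\log L),\qquad m_M=\lambda^{-s}m,\qquad P_M\,d\mathcal H_2=\lambda^{-s}P\,dz .
\end{equation}
In particular, $\F_M(\phi)=\F(\lambda^{-s}\phi)+O(R\log L)$ for bounded $\phi$ supported there.

\begin{proposition}\label{defects}
If $X$ is $\Theta$-minimal, then in every window and for every weight $\phi$,
\[
\D+|\F(\phi)|\le C(R\log^2L+\Theta).
\]
\end{proposition}

\begin{proof}
Let $D\subset D_{2R}$ be a disc. Removing the sites in $D$ lowers $\Omega$ by at least $\sum_{x\in D}(U_M-m_M)$. In their place insert the points of the set $Y$ of Lemma \ref{competitor} that lie in $D$ at distance at least $1$ from $\partial D$. Their interaction with the sites outside $D$ is $O(R\log R)$. Minimality, \eqref{transfer} and Lemma \ref{competitor} give
\[
\F_M(1_D)\le CR\log^2L+\Theta .
\]

Let $\chi$ be a smooth radial nonincreasing cutoff that equals $1$ on $D_R$ and is supported in $D_{2R}$. Integrating over level sets gives the same upper bound for $\F_M(\chi^2)$. Proposition \ref{stability}, at scale $2R$, then bounds $\sum_{x\in D_R}\delta^2$. Replacing $R$ by $5R$ bounds $\D$.

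If $\phi$ is a weight with $|\phi|\le1/2$, then $\chi^2\pm\phi=(\chi\sqrt{1\pm\phi})^2$. So Proposition \ref{stability} gives $\pm\F_M(\phi)\ge-\F_M(\chi^2)-CR\log L$, and \eqref{transfer} completes the proof.
\end{proof}

We now come to the main variation. We cut along the line $z_1=t$, move one side by a smoothed version of $b$, and fill or close the gap. We write $b_1$ for the first component of $b$.

\begin{proposition}\label{slip}
Let $X$ be a Delone critical point of $\Omega$, and let $b$ be a slip field in a window with $R\ge C$. For $|t|\le2R$ there are a $(\sigma/2)$-separated configuration $X_t$, a signed measure $\gamma_t$ with $\|\gamma_t\|\le CR$, and a number $c_t\ge1$, with the following properties.
\begin{enumerate}
\item $X_t$ is obtained from $X$ by changes inside $D_{3R}$: sites are moved by at most $C$, the measure $\gamma_t$ is added, and then at most $Cc_t$ atoms are discarded.
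\item $\int\gamma_t(\C)\,dt=\sum_xb_1(x)$ and $\int c_t\,dt\le C(R+\Q(b)\log R)$.
\item With all integrals taken over $[-2R,2R]$,
\[
\int\big(\Omega(X_t)-\Omega(X)\big)dt=\sum_x\lambda^{-s}\,b\cdot\Sigma\mathbf e_1+O\big(\Q(b)\log R+\D+R\log L\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{(i) Preliminaries.} Let $\nu$ be the counting measure of the sites in $D_{c_0L/2}$. The other sites act as an external field. We absorb it by replacing $m_M$ with a function $\tilde m$, which on $D_{10R}$ satisfies $\tilde m=m_M+O(1/L)$ and $|\nabla^2\tilde m|\le CL^{-2}$.

Cut off $K$ smoothly, so that it vanishes for $|x-y|\le\sigma/4$ and is unchanged for $|x-y|\ge\sigma/2$. Write $\langle\cdot,\cdot\rangle$ for the bilinear form with this kernel. Up to a constant, $\Omega$ extends to signed measures as
\[
\Omega(\nu')=\langle\nu',\nu'\rangle-\int\tilde m\,d\nu' .
\]
Criticality means that $2\sum_y\nabla_xK(x,y)=\nabla\tilde m(x)$ at each site $x\in D_{10R}$.

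For bounded vectors $\xi,\xi'$ and $r=|x-y|$, the remainder in the first-order Taylor expansion of $K(x+\xi,y+\xi')$ is at most
\begin{equation}\label{taylor}
C(1+r)^{-5}|\xi-\xi'|^2+CL^{-2}(1+r)^{-3}(|\xi|^2+|\xi'|^2).
\end{equation}
For displacements supported in $D_{3R}$, the second term has a bounded sum over all pairs.

Let $Tx=x+b(x)$ and $\beta=\nu-T\nu$, where $T\nu$ is the push-forward. We claim that $\|\beta\|\le C\Q(b)$. If $Tx=Tx'$ with $x\ne x'$, then $\sigma\le|b(x)-b(x')|=|x-x'|\le C$. If a site $y$ is not in the image of $T$, then $b(y)\ne0$, so $y$ is good and has a neighbor $x$ within $2\epsilon_0$ of $y-b(y)$. As $Tx$ is a site different from $y$, we get $|b(x)-b(y)|\ge\sigma/2$. This proves the claim.

\smallskip
\textbf{(ii) The construction.} Superscripts $+$ and $-$ denote restriction to $\{z_1>t\}$ and $\{z_1\le t\}$. Put
\[
\gamma=\gamma_t=(T\nu)^+-T(\nu^+)=\sum_x\big(1_{(Tx)_1>t}-1_{x_1>t}\big)\delta_{Tx},
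\]
where $\delta_{Tx}$ is the unit mass at $Tx$. This measure lies within distance $C$ of the cut. It satisfies $\|\gamma\|\le CR$, the first identity in (2), and
\begin{equation}\label{split}
\nu^+-\gamma=T(\nu^+)+\beta^+,\qquad\nu^-+\gamma=T(\nu^-)+\beta^- .
\end{equation}

Extend $b$ to a function $\bar b$ that is constant on each Voronoi cell. Let $\eta$ be a mollifier supported in $D_1$. For $z_1>t$ put
\[
\tau(z)=1+\frac{z_1-t}{10},\qquad u(z)=\int\bar b(z-\tau(z)w)\,\eta(w)\,dw,\qquad Sz=z+u(z).
\]
The field $u$ is bounded and supported in $D_{2R}$. Define
\[
\nu'=\nu^-+\gamma+S(\nu^+).
\]
Let $\sum'$ denote a sum over the pairs $x\in X^+$, $y\in X^-$, and put
\begin{align*}
c_t=1&+\sum_{\substack{x,y\in X^+\\x\ne y}}\frac{|u(x)-u(y)|^2}{|x-y|^5}+\sum_{x\in X^+}\frac{|u(x)-b(x)|^2}{\tau(x)^3}\\
&+{\sum}'\,\frac{|b(x)-b(y)|^2}{|x-y|^5}+\int\frac{d|\beta|(y)}{1+|y_1-t|}.
\end{align*}

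We bound the integral of each term over $t$. Put $V(\tau)=\sum_{|x-y|\le C\tau}|b(x)-b(y)|^2$, so that $\int_1^\infty\tau^{-4}V(\tau)\,d\tau\le C\Q(b)$. The supremum of $|\nabla u|^2$ over a unit neighborhood of $z$ is at most
\[
C\tau^{-6}\sum_{|x-z|,\,|y-z|\le C\tau}|b(x)-b(y)|^2,\qquad\tau=\tau(z).
\]
By integration along segments, the first sum in $c_t$ is at most $C$ times the integral of this quantity over the half-plane. For fixed $z$, change variables from $t$ to $\tau$. The integral of the first sum is then at most $C\int\tau^{-4}V$.

In the same way, the second sum contributes at most $C\int\tau^{-5}V$. In the third, each pair is counted for a set of $t$ of length at most $|x-y|$. The last term contributes at most $C\|\beta\|\log R$. This proves (2).

Now mark the following places:
\begin{itemize}
\item pairs in $X^+$ at distance at most $C$ with $|u(x)-u(y)|>\sigma/8$;
\item sites of $X^+$ within distance $C$ of the cut with $|u(x)-b(x)|>\sigma/8$;
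\item atoms of $\beta$ within distance $C$ of the cut.
\end{itemize}
There are at most $Cc_t$ marks. Near the cut and away from the marks, \eqref{split} shows that $\nu'$ is obtained from $T\nu=\nu$ by moving points by at most $\sigma/8$. Farther from the cut, $\nu'$ equals $\nu^-$ or $S(\nu^+)$. So discarding all atoms within distance $C$ of the marks leaves a $(\sigma/2)$-separated configuration, which we call $X_t$. This changes $\Omega$ by $O(c_t)$, and proves (1).

\smallskip
\textbf{(iii) The energy.} By \eqref{taylor} and criticality,
\begin{equation}\label{e1}
\Omega(S(\nu^+))-\Omega(\nu^+)=-2{\sum}'u(x)\cdot\nabla_xK+O(c_t).
\end{equation}
An atom of $\beta$ at $y$ interacts with the opposite half-plane by at most $C(1+|y_1-t|)^{-1}$, because $s\ge3$. Hence \eqref{split} and \eqref{taylor} give
\begin{align}
\langle S(\nu^+),\nu^-+\gamma\rangle-\langle\nu^+,\nu^-\rangle&={\sum}'\big(u(x)\cdot\nabla_xK+b(y)\cdot\nabla_yK\big)+O(c_t),\label{e2}\\
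\langle\nu^+-\gamma,\nu^-+\gamma\rangle-\langle\nu^+,\nu^-\rangle&={\sum}'\big(b(x)\cdot\nabla_xK+b(y)\cdot\nabla_yK\big)+O(c_t).\label{e3}
\end{align}
By bilinearity,
\begin{equation}\label{e4}
\Omega(\nu^-+\gamma)-\Omega(\nu^-)=\langle\gamma,\nu\rangle-\int\tilde m\,d\gamma-\big[\langle\nu^+-\gamma,\nu^-+\gamma\rangle-\langle\nu^+,\nu^-\rangle\big].
\end{equation}
The difference $\Omega(\nu')-\Omega(\nu)$ is the sum of \eqref{e1}, twice \eqref{e2}, and \eqref{e4}. The terms containing $u$ cancel, and we obtain
\[
\Omega(X_t)-\Omega(X)=\int(U_M-m_M)\,d\gamma+{\sum}'\big(b(y)\cdot\nabla_yK-b(x)\cdot\nabla_xK\big)+O(c_t).
\]

Integrate over $t$. A pair is separated by the cut for a set of $t\in\R$ of length $|x_1-y_1|$. The restriction to $|t|\le2R$ affects only pairs at distance at least $R$, which contribute $O(R)$. The two main terms therefore become
\[
\sum_xb_1(x)\,(U_M-m_M)(Tx)-\sum_xb(x)\cdot\sum_y(x_1-y_1)\nabla_xK(x,y)+O(R).
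\]
By \eqref{kernel} and \eqref{transfer}, this equals $\sum\lambda^{-s}b\cdot\Sigma\mathbf e_1+O(R\log L)$ once $Tx$ is replaced by $x$ in the first sum.

To justify the replacement, let $w=\lambda^{-s}(U-C_s\rho^{s/2})$. Up to $O(L^{-1}\log L)$, the function $U_M-m_M$ is the sum of $w$ and a $(C/L)$-Lipschitz function. For the latter the replacement costs $O(R)$. For $w$ it costs at most
\[
\sum_{b(x)\ne0}|b(x)-b(Tx)|\,|w(Tx)|+C\|\beta\|\le C\big(\Q(b)+\D\big),
\]
by Lemma \ref{stress}. This proves (3).
\end{proof}

\begin{proposition}\label{smooth}
If $X$ is $\Theta$-minimal, then in every window and for every weight $\phi$,
\[
\Big|\sum_x\phi(x)-\int\phi\rho\Big|\le CR(\Theta+\log^5L).
\]
\end{proposition}

\begin{proof}
We may assume $R\ge C$. Apply Proposition \ref{slip} to the random field of Lemma \ref{random}, and take expectations. Lemma \ref{stress} and the Cauchy--Schwarz inequality control the error in $\E\,b$. With Proposition \ref{defects} we get, for $\phi$ as in Lemma \ref{random},
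\begin{equation}\label{mean}
\E\int\big(\Omega(X_t)-\Omega(X)\big)dt=\pm\frac3{2\pi}\sum_x\lambda^{-s}h\phi\,\Sigma_{11}+O\big(R(\Theta+\log^5L)\big).
\end{equation}
For both signs the left side is at least $-4R\Theta$. So the sum on the right is $O(R(\Theta+\log^5L))$. The same holds for $\Sigma_{22}$, by cutting in the other direction.

We may absorb the factor $\lambda^{-s}h$ into $\phi$, and treat the positive and negative parts of a weight separately. Since $\operatorname{tr}\Sigma=(2+s)(U-C_s\rho^{s/2})$, every weight satisfies
\[
\Big|\sum_x\phi\,(U-C_s\rho^{s/2})\Big|\le CR(\Theta+\log^5L).
\]
Subtract this sum from $\F(\phi)$, which is bounded by Proposition \ref{defects}. The difference is
\[
\frac s2C_s\Big(\int\phi\rho^{1+s/2}-\sum_x\phi\rho^{s/2}\Big).
\]
Replacing $\phi$ by $\phi\rho^{-s/2}$ finishes the proof.
\end{proof}

The variations above change the number of points, whereas $\hat\omega_N$ is minimal only for fixed $N$. The same variations show that this constraint costs very little.

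\begin{lemma}\label{canonical}
The set $L\hat\omega_N$ is $\Theta$-minimal with $\Theta=C\log^{15}L$.
\end{lemma}

\begin{proof}
This set is a critical point of $\Omega$, and it is Delone by Theorem \ref{thmA}. Let $X^*$ minimize $\Omega$ among all finite subsets of $M$; it exists because $\Omega\to\infty$ as the cardinality grows. It suffices to find an $N$-point set $Y$ with $\Omega(Y)\le\Omega(X^*)+C\log^{15}L$.

Deleting a site of $X^*$ cannot lower $\Omega$, so $2U_M\le m_M$ on $X^*$, and $X^*$ is separated. Adding a point cannot lower $\Omega$ either. As $m_M\ge c$, the covering radius of $X^*$ is therefore bounded. Thus $X^*$ is $0$-minimal. Proposition \ref{smooth} and a partition of unity give
\begin{equation}\label{deficit}
|\#X^*-N|\le CL\log^5L .
\end{equation}

Take a window with $R\ge C\log^5L$, and a cutoff $\phi$ equal to $1$ on $D_{R/2}$. Apply Proposition \ref{slip} to $X^*$, with $b$ from Lemma \ref{random} and with $t$ uniform in $[-2R,2R]$. The variables $\Omega(X_t)-\Omega(X^*)$ and $c_t$ are nonnegative. They have mean $O(\log^5L)$, by \eqref{mean} and the bound that follows it, and by Proposition \ref{slip}(2).

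The variable $\pm\gamma_t(\C)$ is at most $CR$ and has mean at least $cR$. So it exceeds $cR/2$ with probability at least $c$. By Markov's inequality, there is a change inside $D_{3R}$ that raises $\Omega$ by at most $C\log^5L$ and alters the cardinality, in the direction we choose, by between $cR$ and $CR$.

Let $R_0=c'L\log^{-5}L$ with $c'$ small. There are at least $c(L/R_0)^2$ windows of radius $3R_0$ at mutual distance at least $R_0$. We use them one at a time. If the cardinality differs from $N$ by $k$, we make the change above with $R=\min(R_0,|k|/C)$ in a new window.

By \eqref{deficit}, after $O(L\log^5L/R_0)+O(\log L)=O(\log^{10}L)$ steps we have $|k|\le C\log^5L$. For small $c'$ there are enough windows. We then add or delete $|k|$ single points, at a bounded cost for each.

Each change moves $O(R_0^2)$ points by a bounded amount and adds or removes $O(R_0)$ points. So the interaction between two changes is $O(R_0^{2-s})$, which is negligible. The total cost is $O(\log^{15}L)$.
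\end{proof}

\subsection{Proofs of the main theorems}
Both theorems are trivial for bounded $N$. Let $X=L\hat\omega_N$, and let $\mu$ be its counting measure minus $\rho_M\mathcal H_2$. Then $\mu(M)=0$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{smooth} and Lemma \ref{canonical}, every weight at scale $R$ satisfies
\begin{equation}\label{final}
\Big|\int\phi\,d\mu\Big|\le CR\log^{15}L .
\end{equation}
For each dyadic $R$ with $1\le R\le cL$, choose a smooth partition of unity $\{\phi_{R,i}\}$ on $M$ with bounded overlap. We take $\phi_{R,i}$ to be supported in a geodesic ball of radius $R$ about a point $z_{R,i}$, with $j$th derivatives $O(R^{-j})$. For a function $f$ on $M$ put $f_R=\sum_if(z_{R,i})\phi_{R,i}$. Then
\begin{equation}\label{dyadic}
f_R-f_{2R}=\sum_{i,j}\big(f(z_{R,i})-f(z_{2R,j})\big)\phi_{R,i}\phi_{2R,j}.
\end{equation}

(1) Let $f$ be $1$-Lipschitz on $M$. After subtracting a constant, $|f|\le CL$. The sum \eqref{dyadic} has $O(N/R^2)$ terms, with coefficients $O(R)$. By \eqref{final}, each scale contributes $O(N\log^{15}L)$ to $\int f\,d\mu$. So does $f_R$ at the largest scale, and $f-f_1$ contributes $O(N)$. Hence $|\int f\,d\mu|\le CN\log^{16}L$. Rescaling to $A$ gives (1).

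(2) Let $f$ be the indicator of $LB$, and put $\ell'=1+\ell L$. If $\ell'$ is less than a small multiple of $L$, then $LB$ or its complement lies in a ball of radius $C\ell'$. Since $\mu(M)=0$, we may assume that $LB$ does. In either case, at the scale $R\asymp\min(\ell',cL)$ the function $f_R$ is a combination of a bounded number of weights.

At each smaller scale, only $O(\ell'/R)$ coefficients in \eqref{dyadic} are nonzero. So each scale contributes $O(\ell'\log^{15}L)$. Finally, $f-f_1$ is supported within distance $C$ of the boundary curve and contributes $O(\ell')$. Summing over the scales gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{crystal}]
If $\epsilon\le C/L$, the bound exceeds $N$ for a suitable constant. Otherwise apply Lemma \ref{chart} in a chart, at scale $1$ and with $L$ in place of $R$. It shows that a site is $\epsilon$-hexagonal whenever $\delta\le c\epsilon$ at all sites within a bounded distance of it. So a window contains at most $C\epsilon^{-2}\D$ sites that are not $\epsilon$-hexagonal.

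The ball of radius $rL$ about $La$ is covered by a bounded number of windows with $R\le C(1+rL)$. By Proposition \ref{defects} and Lemma \ref{canonical}, each of them has $\D\le C(R\log^2L+\log^{15}L)$. This proves the theorem.
\end{proof}

\end{document}
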